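# Even-dimensional links are slice, and the parafree conjecture holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth link of 2-spheres in $S^4$ is slice, and likewise in every even dimension. The main step is a proof of Baumslag's parafree conjecture in its strong form: finitely generated parafree groups are virtually free-by-cyclic, finitely presented, of cohomological dimension at most two, and have trivial second homology. We also characterize the surface-links in $S^4$, orientable or not, that are concordant to split links. Finally, we show that the transfinite invariants of Orr and Levine vanish for classical links.

## 1. Introduction

Manifolds and embeddings are smooth, and homology is integral unless indicated. We write $\gamma_j\pi$ for the lower central series of a group $\pi$, and $\gamma_\omega\pi$ for its intersection.

Carter, Kamada, Saito and Satoh [CKSS] classified unoriented surface-links in $S^4$ up to bordism, following Sanderson's classification in the oriented case. A bordism may change the topology of the surfaces. If it is required to be an embedded product, one obtains *concordance*. Here even the case of spheres has been open: is every link of 2-spheres in $S^4$ slice? This is Problem 1.56 of Kirby's list and Problem 4.40 of [K3]; see [MS] for its status in October 2026.

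The best previous results are as follows.

- Even-dimensional knots are slice (Kervaire [Ke]), and so are even-dimensional boundary links (Gutiérrez, Cappell–Shaneson; see [CS]).
- Cochran [Co] gave sufficient conditions for sliceness in terms of the link group. Le Dimet [LD] related the problem to the homotopy groups of a localization of a wedge of circles.
- Every link of 2-spheres in $S^4$ is link-homotopically trivial (Bartels–Teichner [BT]).

**Theorem A.** *Let $n\ge2$ be even. Every link of $n$-spheres in $S^{n+2}$ bounds a union of disjoint embedded discs in $D^{n+3}$.*

The difficulty is group-theoretic. A group is *parafree* if it is residually nilpotent and has the same lower central quotients as a free group [Ba]. If $\pi$ is the group of a link as in Theorem A, then $\pi/\gamma_\omega\pi$ is finitely generated and parafree.

The parafree conjecture asserts that $H_2(G)=0$ for every finitely generated parafree group $G$. Its strong form adds that $\operatorname{cd}G\le2$. Finite presentability of these groups has also been open. Fisher, Linton and Sánchez-Peralta [FLS] showed that, assuming $\operatorname{cd}G\le 2$, the conjecture for $G$ is equivalent to coherence of $G$. The analogues for Lie rings and associative algebras are false [IM].

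**Theorem B.** *Let $G$ be a finitely generated residually-$p$ group whose pro-$p$ completion is a free pro-$p$ group. Then $G$ has a free-by-cyclic normal subgroup of $p$-power index. Moreover, $G$ is finitely presented, $\operatorname{cd}G\le2$, and $H_2(G)=0$. In particular, these conclusions hold for every finitely generated parafree group.*

The free kernel may have infinite rank.

Now let $L=L_1\cup\dots\cup L_m\subset S^{n+2}$ be any closed $n$-manifold with components $L_i$. The group $C_i=H_1(S^{n+2}\setminus L_i)$ is $\mathbb Z$ if $L_i$ is orientable and $\mathbb Z/2$ otherwise. It is generated by the class $c_i$ of a meridian $\mu_i$. Put
$$\pi=\pi_1(S^{n+2}\setminus L),\qquad \Phi=C_1*\dots*C_m,$$
and let $\widehat\Phi$ be the pro-2 completion of $\Phi$. Consider the condition

> $(\ast)$ There is a homomorphism $\rho:\pi\to\widehat\Phi$ sending each $\mu_i$ to a conjugate of $c_i$.

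A link is *split* if its components lie in pairwise disjoint balls.

**Theorem C.** *A surface-link in $S^4$, orientable or not, is concordant to a split link if and only if it satisfies $(\ast)$. Two such links are concordant if and only if corresponding components are diffeomorphic and have equal normal Euler numbers. An orientable surface-link is concordant to a trivial one if and only if $\pi/\gamma_j\pi$ is free nilpotent on the meridians for every $j$.*

Thus the lower central quotients, which underlie the Milnor-type invariants of [AMY], are the complete obstruction to null-concordance in the orientable case.

**Corollary D.** *Levine's algebraic closure of a finitely generated free group $F$ is residually nilpotent and has the homology of $F$. If a link in $S^3$ has vanishing Milnor invariants, then its group satisfies $[\pi,\gamma_\omega\pi]=\gamma_\omega\pi$, and its transfinite Orr and Levine invariants vanish.*

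Whether these invariants always vanish was an open question; see [CO].

**Method.** Section 2 proves a form of Kielak's Novikov-ring theorem [Ki], following the argument of Okun and Schreve [OS]. We include the proof because we need a subgroup of $p$-power index. The main new argument is in Section 3. A rank count in a free pro-$p$ group splits the kernel of a suitable character as a free product, and a normalizer argument then shows that this kernel is free. Sections 4 and 5 carry out the surgery, following the strategy of [Ke] and [Co].

**Standard facts.** Write $d(\mathbf K)$ for the minimal number of topological generators of a pro-$p$ group $\mathbf K$. We use the following; see [RZ].

- **(P1)** Closed subgroups of free pro-$p$ groups are free pro-$p$. An open subgroup of index $a$ in a free pro-$p$ group of rank $d$ has rank $1+a(d-1)$.
- **(P2)** Finitely generated pro-$p$ groups are Hopfian, and generation can be tested on the mod-$p$ abelianization. In particular, any $d$ generators of a free pro-$p$ group of rank $d$ form a basis.
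- **(P3)** If $H\lhd\Gamma$ has $p$-power index, its pro-$p$ completion is its closure in the pro-$p$ completion of $\Gamma$.
- **(P4)** The abstract free product of finitely many pro-$p$ groups embeds in their free pro-$p$ product. In the latter, each nontrivial factor is its own normalizer [RZ, §9.1].

We also use Stallings' theorem [St]: a homomorphism that is bijective on $H_1$ and surjective on $H_2$ induces isomorphisms on all lower central quotients. It therefore induces isomorphisms on pro-$p$ completions.

## 2. Finite generation over the kernel of a character

In Sections 2 and 3, $G\ne1$ satisfies the hypotheses of Theorem B, $\mathbf G\supset G$ is its pro-$p$ completion, and $k=\mathbb F_p$.

**Proposition 2.1.** *Let $A$ be a square matrix over $kG$ whose augmentation is invertible over $k$. Let $M$ be a left $kG$-module generated by the entries of a column $v$ with $Av=0$. Then there are a normal subgroup $H$ of $p$-power index and an epimorphism $\phi:H\to\mathbb Z$ such that $M$ is finitely generated over $k[\ker\phi]$.*

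### Two chains of subgroups

Put $G_0=K_0=G$ and
$$G_{i+1}=[G_i,G_i]G_i^p,\qquad K_{i+1}=\ker\big(G_i\to H_1(G_i)/\text{torsion}\big).$$
These subgroups are normal in $G$. The $G_i$ have $p$-power index and trivial intersection.

By (P1) and (P3), $H_1(G_i)$ has positive rank and no $p$-torsion. Hence $K_i\le G_i$ for all $i$. We also have $K_{i+1}\le K_i$, because for $i\ge1$ the group $G_i/K_i\le G_{i-1}/K_i$ is torsion-free abelian. Thus $\bigcap K_i=1$, and
$$Q_i=K_i/K_{i+1}\le G_i/K_{i+1}$$
is free abelian of finite rank.

### Expansions

The Magnus embedding shows that $\mathbf G$ is residually torsion-free nilpotent, so $G$ is bi-orderable. Therefore $kG$ lies in the Malcev–Neumann division ring of series on $G$ with well-ordered support. For $K\le G$, let $\mathcal D(K)$ be the division subring generated by $kK$, and put $\mathcal D=\mathcal D(G)$.

Elements of $\mathcal D(K)$ are supported on $K$. So for $K\lhd J\le G$, the ring generated by $\mathcal D(K)$ and $J$ is a crossed product
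$$\mathcal D(K)[J]=\bigoplus_{Kg\in J/K}\mathcal D(K)g .$$

If $J/K$ is finite, this domain is finite-dimensional over $\mathcal D(K)$, and hence equals $\mathcal D(J)$.

If $J/K$ is free abelian of finite rank, it is an Ore domain with division ring of fractions $\mathcal D(J)$. Each group order on $J/K$ then embeds $\mathcal D(J)$ in the Malcev–Neumann series ring of the crossed product. Thus $x\in\mathcal D(J)$ has an *expansion over $J/K$*,
$$x=\sum_{q\in J/K}x_q,\qquad x_{Kg}\in\mathcal D(K)g,$$
with well-ordered support. We call the $x_q$ its *terms*. Writing $x=ab^{-1}$ with $a,b\in\mathcal D(K)[J]$ shows that a nonzero $x$ has only finitely many leading terms as the order varies.

For $0\le j\le n$, define $R^j_n\subset\mathcal D(K_j)$ by descending induction on $j$. Put $R^n_n=kK_n$. For $j<n$, let $R^j_n$ consist of the elements whose expansions over $Q_j$, for every order, have all terms of the form $rg$ with $r\in R^{j+1}_n$ and $g\in K_j$.

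By descending induction, $R_n^j$ is a subring containing $kK_j$, it is invariant under conjugation by $G$, and $R^j_n\subset R^j_{n+1}$. Put $R^j=\bigcup_nR^j_n$.

**Lemma 2.2.** $R^0=\mathcal D$.

*Proof.* Suppose $0\ne x\in R^j$, and that each leading term $rg$ of $x$ has $r$ invertible in $R^{j+1}$. Choose $n>j$ such that $x\in R^j_n$ and the finitely many $r^{-1}$ lie in $R^{j+1}_n$. For each order, factor out the leading term and invert by a geometric series. This shows $x^{-1}\in R^j_n$. We apply this observation twice.

First let $0\ne x\in kK_j$. Choose $l\ge j$ such that the support of $x$ injects into $G/K_l$. If $j=l$, then $x$ is a monomial. Otherwise its leading coefficients lie in $kK_{j+1}$, and their supports also inject into $G/K_l$. Descending induction on $j$ shows that $x$ is invertible in $R^j$.

In particular, nonzero elements of $R^n_n$ are invertible in $R^n$. A second descending induction shows that nonzero elements of $R^j_n$ are invertible in $R^j$. So $R^0$ is a division ring containing $kG$. ∎

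For an epimorphism $\phi:H\to\mathbb Z$, the *Novikov ring* $\operatorname{Nov}(H,\phi)$ consists of the formal $k$-linear combinations of elements of $H$ whose support meets each set $\{\phi\le c\}$ in a finite set.

If $H\lhd G$ has finite index and transversal $T\ni1$, right multiplication on $kG=\bigoplus_{t\in T}kH\,t$ gives a ring homomorphism $\sigma:kG\to \operatorname{Mat}_T(kH)$.

**Lemma 2.3.** *Let $\Lambda\subset\mathcal D$ be a subring generated by $kG$ and finitely many further elements. There are a subgroup $H=G_i$ and an epimorphism $\phi:H\to\mathbb Z$ such that, for each sign, $\sigma$ extends to an injective ring homomorphism*
$$\Lambda\to \operatorname{Mat}_T(\operatorname{Nov}(H,\pm\phi)).$$

*Proof.* Choose $n\ge1$ with $\Lambda\subset R^0_n$, and put $H=G_{n-1}$. Let
$$\tau:\mathcal D=\bigoplus_{t\in T}\mathcal D(H)t\longrightarrow\mathcal D(H)$$
be the projection to the summand $t=1$. Then $\sigma$ extends to the embedding $\mathcal D\to \operatorname{Mat}_T(\mathcal D(H))$ given by $\sigma(x)_{t,u}=\tau(txu^{-1})$.

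Put $H_j=H\cap K_j$, so that $H_0=H$, $H_n=K_n$ and $H_j/H_{j+1}\le Q_j$. Choose orders on $Q_0,\dots,Q_{n-1}$. They define a lexicographic order on the free abelian group $H/K_n$.

*Claim.* If $x\in R^j_n$, then $\tau(x)\in\mathcal D(H_j)$, and its expansion over $H_j/K_n$ has all terms in $kH$.

This is clear for $j=n$. For $j<n$, write $x=\sum_t y_tt$, where $y_t\in\mathcal D(H_j)$ and $t$ runs over a transversal of $H_j$ in $K_j$ containing 1. Then $\tau(x)=y_1$.

The series ring for $H_j/H_{j+1}$ is a subring of that for $Q_j$. Hence the expansion of $y_t$ over $H_j/H_{j+1}$ is also its expansion over $Q_j$. It follows that $x_q=\sum_t(y_t)_{qt^{-1}}t$, and so $(y_1)_q=\tau(x_q)$.

If $q$ is represented by $h\in H_j$, then $x_q=rh$ with $r\in R^{j+1}_n$, and $(y_1)_q=\tau(r)h$. The lexicographic expansion of $y_1$ is obtained by expanding each $\tau(r)$ over $H_{j+1}/K_n$. The claim follows by descending induction.

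Now let $y$ be one of the finitely many entries of the matrices $\sigma(x)$, where $x$ runs over the additional generators of $\Lambda$. By the claim, its expansion over $H/K_n$ has terms in $kH$. Normalizing a denominator by its leading term, write
$$y=a(1-b)^{-1},\qquad a,b\in\mathcal D(K_n)[H],$$
with $b$ supported on positive elements of $H/K_n$. If a character $\phi$ of $H/K_n$ is positive on this finite support, then the expansion $a\sum_{i\ge0} b^i$ has only finitely many terms in each set $\{\phi\le c\}$. It therefore lies in $\operatorname{Nov}(H,\phi)$.

The same argument applies to the opposite orders and $-\phi$. Altogether, we need $\phi$ to be positive on a finite set of positive elements of $H/K_n$, which we may take to be nonempty. The convex hull of such a set misses 0, so an integral $\phi$ exists. We rescale it to be onto $\mathbb Z$.

Expansion is injective, and products of the resulting series agree with their products in the Novikov ring. So $\sigma$ followed by expansion gives the required homomorphisms. ∎

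*Proof of Proposition 2.1.* We first show that $A$ is invertible over $\mathcal D$. Otherwise $zA=0$ for a nonzero row $z$ over $\mathcal D$. Lemma 2.3 then gives $H$, $\phi$ and a nonzero matrix $Z$ over $\operatorname{Nov}(H,\phi)$ with $Z\sigma(A)=0$.

The ring $k[G/H]$ is local, so $A$ is invertible over it. Equivalently, the augmentation of $\sigma(A)$ is invertible. Hence the image of $\sigma(A)$ under $h\mapsto s^{\phi(h)}$ has nonzero determinant, and is invertible over $k((s))$.

For large $l$, the matrix $Z$ remains nonzero over the Novikov ring of $H'=H/(G_l\cap\ker\phi)$, since each of its homogeneous parts has finite support. The kernel of $H'\to\mathbb Z$ is a finite $p$-group, so $\operatorname{Nov}(H',\phi)\to k((s))$ is onto with nilpotent kernel. Thus $\sigma(A)$ is invertible over $\operatorname{Nov}(H',\phi)$, a contradiction.

Now apply Lemma 2.3 afresh to the entries of $A^{-1}$. We obtain $H$ and $\phi$ such that $\sigma(A)$ is invertible over both rings $\operatorname{Nov}(H,\pm\phi)$. Truncating the inverses gives matrices $B_\pm,E_\pm$ over $kH$ and an integer $c\ge1$ with
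$$B_\pm\sigma(A)=1-E_\pm,\qquad \operatorname{supp}E_\pm\subset\{1\le\pm\phi\le c\}.$$

The entries of the column $w=(tv_i)_{t,i}$ generate $M$ over $kH$, and $\sigma(A)w=0$. Hence $w=E_+w=E_-w$.

Let $M_j$ be the $k$-span of the entries of the columns $hw$ with $\phi(h)=j$. Each $M_j$ is finitely generated over $k[\ker\phi]$, and
$$M_j\subset M_{j+1}+\dots+M_{j+c},\qquad M_j\subset M_{j-1}+\dots+M_{j-c}.$$
Therefore $M=M_1+\dots+M_c$. ∎

## 3. Proof of Theorem B

Bars denote closures in $\mathbf G$. Choose elements of $G$ representing a basis of $H_1(G;k)$. By (P2) they form a basis of $\mathbf G$. They generate a free group $F\le G$ whose pro-$p$ completion is $\mathbf G$.

### Step 1. Choosing a character

Let
$$M=\ker\big(k[G/F]\to k\big).$$
This module is generated by the elements $gF-F$, with $g$ in a finite generating set of $G$. The homology exact sequence and Shapiro's lemma give
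$$H_0(G;M)=\operatorname{coker}\big(H_1(F;k)\to H_1(G;k)\big)=0.$$
Thus $M=IM$, where $I$ is the augmentation ideal. A column $v$ of generators therefore satisfies $Av=0$ for some square matrix $A\equiv1\pmod I$.

Proposition 2.1 gives $H$ and $\phi$ such that $M$ is finitely generated over $kN$, where $N=\ker\phi$. We will prove that $N$ is free. Fix $s\in H$ with $\phi(s)=1$.

By (P3), $\overline H$ is the pro-$p$ completion of both $H$ and $F\cap H$. So $\phi$ extends continuously to $\overline H\to\mathbb Z_p$, and it is nonzero on $F\cap H$. Using Nielsen moves, choose a basis $t,u_1,\dots,u_r$ of $F\cap H$ with
$$\phi(t)=e>0,\qquad \phi(u_l)=0.$$
This is also a basis of $\overline H$. The group $F\cap N$ is generated by the elements $t^ju_lt^{-j}$. Put
$$U=\{s^it^ju_lt^{-j}s^{-i}:\ 0\le i<e,\ j\in\mathbb Z,\ 1\le l\le r\}\subset N.$$

### Step 2. The group $N$ is generated by $U$ and a finite set

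Since $F$ is dense, $H$ acts transitively on $G/F$. The $N$-orbits are represented by $y_i=s^iF$ for $0\le i<e$. The stabilizer of $y_i$ in $N$ is $s^i(F\cap N)s^{-i}$, which lies in $\langle U\rangle$.

Choose a finite set $S\subset N$ such that a finite set of $kN$-generators of $M$ is supported on $\bigcup_i Sy_i$. Put $N'=\langle S\cup U\rangle$. Then $xy_i\mapsto xN'$, for $x\in N$, is a well-defined $N$-equivariant surjection $G/F\to N/N'$.

Its linearization maps $M$ onto $\ker(k[N/N']\to k)$. It also kills the chosen generators of $M$. Hence $N=N'$.

### Step 3. A lower bound on ranks

For finite $V\subset U$, put $P_V=\langle S\cup V\rangle$. We claim that
$$d(\overline{P_V})\ge|V|.\tag{1}$$

Let $\langle\zeta\rangle$ be cyclic of order $p^a$, and let $E$ be the free $k\langle\zeta\rangle$-module with basis $b_1,\dots,b_r$. Define a continuous homomorphism
$$\overline H\to E\rtimes\langle\zeta\rangle,\qquad t\mapsto\zeta^e,\quad u_l\mapsto b_l.$$
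Its projection to $\langle\zeta\rangle$ is $h\mapsto\zeta^{\phi(h)}$, since this holds on a basis. So $\overline{P_V}$ maps into the elementary abelian group $E$, and
$$s^it^ju_lt^{-j}s^{-i}\longmapsto\zeta^{\,i+ej}b_l.$$
The integer $i+ej$ determines $(i,j)$. For large $a$, the images of the elements of $V$ are therefore linearly independent over $k$. This proves (1).

### Step 4. Splitting $N$

By (1), the integer $\delta(V)=d(\overline{P_V})-|V|$ is nonnegative. It does not increase when $V$ is enlarged, because adding one element raises $d(\overline{P_V})$ by at most one. Choose $V_0$ minimizing $\delta$, and put $P=P_{V_0}$. For every finite $V$ with $V_0\subset V\subset U$ we then have
$$d(\overline{P_V})=d(\overline P)+|V\setminus V_0|.$$

Both closures are free pro-$p$ groups by (P1). By (P2), a basis of $\overline P$ together with $V\setminus V_0$ is a basis of $\overline{P_V}$. So $\overline{P_V}$ is the free pro-$p$ product of $\overline P$ and the free pro-$p$ group on $V\setminus V_0$.

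By (P4), $P_V$ is the abstract free product of $P$ and the free group on $V\setminus V_0$. Taking the union over $V$ and using Step 2 gives
$$N=P*\operatorname{Free}(U\setminus V_0),\qquad P\text{ finitely generated}.\tag{2}$$

### Step 5. The group $N$ is free

Applying Grushko's theorem to $P$, write
$$N=A_1*\dots*A_c*F',$$
where $F'$ is free and the $A_i$ are finitely generated, freely indecomposable and noncyclic. Suppose $c\ge1$.

By the Kurosh subgroup theorem, the conjugates of the $A_i$ are exactly the maximal noncyclic freely indecomposable subgroups of $N$. So conjugation by $s$ permutes their finitely many $N$-conjugacy classes. Hence some $g\in H$ with $\phi(g)\ne0$ normalizes $A_1$.

Let $\mathbf K=\overline{\langle A_1,g\rangle}$, a finitely generated free pro-$p$ group. Its quotient by the normal subgroup $\overline{A_1}$ is procyclic and maps nontrivially to $\mathbb Z_p$ under $\phi$. Thus $\mathbf K/\overline{A_1}\cong\mathbb Z_p$.

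The subgroup $\overline{\langle A_1,g^{p^a}\rangle}$ has index $p^a$ in $\mathbf K$. By (P1),
$$1+p^a\big(d(\mathbf K)-1\big)\le d(\overline{A_1})+1\qquad\text{for all }a.$$
This forces $\mathbf K\cong\mathbb Z_p$, and then $\overline{A_1}=1$, a contradiction. So $N$ is free, and $H=N\rtimes\langle s\rangle$.

### Step 6. Finiteness and homology

Feighn and Handel [FH] proved that finitely generated subgroups of free-by-cyclic groups are finitely presented, with no restriction on the rank of the free kernel. Hence $H$ and $G$ are finitely presented.

Since $\operatorname{cd}H\le2$ and $G$ is torsion-free, Serre's theorem gives $\operatorname{cd}G\le2$ [Br, VIII.3]. In particular, $H_2(G)$ is torsion-free. By transfer, it remains to show that $H_2(H;\mathbb Q)=0$.

Consider the finitely generated $\mathbb Q[s^{\pm1}]$-module $\mathcal A=H_1(N;\mathbb Q)$. The Wang sequence gives
$$H_2(H;\mathbb Q)=\ker(s-1),\qquad \dim\operatorname{coker}(s-1)=b_1(H)-1=r,$$
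where $s-1$ acts on $\mathcal A$.

The elements of $U$ represent the classes $s^j[u_l]$, with $j\in\mathbb Z$ and $1\le l\le r$. By (2), these classes are linearly independent once finitely many are omitted. Any relation among the $[u_l]$ over $\mathbb Q[s^{\pm1}]$ can be multiplied by a large power of $s$ to avoid the omitted classes. So $\operatorname{rank}\mathcal A\ge r$. The structure theorem for modules over a principal ideal domain now gives
$$\dim\ker(s-1)=\dim\operatorname{coker}(s-1)-\operatorname{rank}\mathcal A\le0.$$
Thus $H_2(G)=0$.

Finally, a finitely generated parafree group is residually free nilpotent, hence residually-$p$. It has the same finite $p$-quotients as a free group, so its pro-$p$ completion is free. This proves Theorem B. ∎

A finitely presented group of cohomological dimension at most two is of type $FP$. It therefore has a classifying space with finite skeleta [Br, VIII.7].

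## 4. A quotient of the link group

Let $L$ satisfy $(\ast)$. From now on, put $G=\rho(\pi)\le\widehat\Phi$ and $g_i=\rho(\mu_i)$. The $g_i$ normally generate $G$. Define $\iota:\Phi\to G$ by $c_i\mapsto g_i$.

**Lemma 4.1.**

1. *$G$ has a classifying space $BG$ with finite skeleta.*
2. *The map $H_1(\pi)\to H_1(G)$ is an isomorphism, and $\iota$ is an isomorphism on all integral homology groups.*
3. *Each $\langle g_i\rangle$ is its own normalizer in $G$.*

*Proof.* The group $H_1(\pi)=\bigoplus C_i$ injects into $\widehat\Phi^{\,ab}=\bigoplus\widehat{C_i}$. So $\pi\to G$ and $\iota$ are isomorphisms on $H_1$. By (P2), the maps of pro-2 completions $\widehat\Phi\to\widehat G\to\widehat\Phi$ are surjective, and hence bijective.

Let $\Phi^+$ and $G^+$ be the kernels of the homomorphisms to $\mathbb Z/2$ sending every $c_i$, respectively every $g_i$, to 1. The group $\Phi^+$ is free by the Kurosh theorem. By (P3), $\Phi^+\to G^+$ induces an isomorphism of pro-2 completions. Since $G^+$ is finitely generated and residually-2, Theorem B applies to it. This proves (1), as that property passes to finite extensions.

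We have $H_j(G^+)=0$ for $j\ge2$, and $H_1(G^+)$ has no 2-torsion. Hence $\Phi^+\to G^+$ is an isomorphism on mod-2 homology. Comparing Lyndon–Hochschild–Serre spectral sequences shows the same for $\iota$.

With coefficients in $\mathbb Z[1/2]$, transfer shows that $\Phi$ and $G$ have no homology above degree 1. So $\iota$ is also an isomorphism with these coefficients. Together these facts give (2).

By (P4), an element of $G$ normalizing $\langle g_i\rangle$ lies in the closure of $\langle g_i\rangle$. This closure maps isomorphically to $\widehat{C_i}\subset\widehat\Phi^{\,ab}$, while the image of $G$ in $\widehat\Phi^{\,ab}$ is $\bigoplus C_j$. This gives (3). ∎

Let $\nu L_i$ be a closed tubular neighbourhood of $L_i$, and put $Y_i=\partial\nu L_i$. The meridian generates a normal subgroup of $\pi_1Y_i$. By Lemma 4.1(3), with a suitable base path, $\pi_1Y_i$ has image $\langle g_i\rangle$ in $G$. Comparing in $H_1$, we see that the map $\pi_1Y_i\to G$ is the composite
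$$\pi_1Y_i\longrightarrow H_1(S^{n+2}\setminus L_i)=C_i\xrightarrow{\ \iota\ }G.\tag{3}$$

## 5. Constructing the concordance

**Proposition 5.1.** *Suppose that $L$ satisfies $(\ast)$, and is either a surface-link in $S^4$ or a link of spheres of even dimension $n\ge2$. Then $L$ is concordant to the split union of its components.*

Write $n+3=2q+1$, so that $q\ge2$. "Framed" means stably framed. We use three classical results.

- **(S1)** A map from a compact framed $(2q+1)$-manifold to a connected complex with finite skeleta can be made $q$-connected by framed surgeries in the interior [Wa, Theorem 1.2].
- **(S2)** A compact, framed, $(q-1)$-connected $(2q+1)$-manifold bounded by a sphere can be made contractible by a finite sequence of framed surgeries on interior $q$-spheres [KM, §§5–6].
- **(S3)** Homotopic embeddings of $S^q$ in the interior of a simply connected $(2q+1)$-manifold are isotopic [Ha].

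*Proof.* **Step 1: a closed manifold over $BG$.** View $S^{n+2}\times I$ as the shell between $\partial D^{n+3}$ and a smaller concentric ball $D_0$. Put $L$ in the outer sphere.

For each $i$ separately, choose an ambient isotopy carrying $L_i$ to a submanifold $L_i'$, in such a way that $L'=\bigcup L_i'\subset\partial D_0$ is split. Take the isotopies to be stationary near their ends. Let $T_i\cong\nu L_i\times I$ be the trace of $\nu L_i$ in the shell. Different tubes $T_i$ may intersect, but not near their ends.

Let $P$ be the abstract union of a thin outer collar, a slight enlargement of $D_0$, and the tubes $T_i$, now regarded as disjoint. We smooth corners throughout. The manifold $P$ immerses in $D^{n+3}$ in codimension zero, so it is framed. Its boundary consists of the outer sphere and
$$M=X\ \cup\ \bigsqcup_i(Y_i\times I)\ \cup\ X',$$
where $X$ and $X'$ are the exteriors of $L$ and $L'$.

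Map $X$ to $BG$ using $\rho$. The group $\pi_1X'$ is the free product of the groups of the components. Map $X'$ to $BG$ by abelianizing each free factor and then applying $\iota$. By (3), the resulting maps on the two ends of $Y_i\times I$ are homotopic. They therefore extend to a map $f:M\to BG$.

**Step 2: $(M,f)$ is framed null-bordant.** By Lemma 4.1(2), the map $\bigvee BC_i=B\Phi\to BG$ is an isomorphism on framed bordism. Hence the projections $\lambda_i:G\to C_i$ induce an injection
$$\Omega^{fr}_{n+2}(BG)\longrightarrow\bigoplus_i\Omega^{fr}_{n+2}(BC_i).$$
It suffices to show that each $(M,\lambda_if)$ bounds.

Let $P_i\subset P$ be obtained by omitting all tubes except $T_i$. It is embedded in $D^{n+3}$. The closure of its complement is a framed manifold $W_i\cong X_i\times I$, where $X_i$ is the exterior of $L_i$. Put $M_i=\partial W_i$.

Removing a slightly shrunken copy of $P_i$ from $P$ leaves a framed bordism between $M$ and $M_i$. Up to homotopy, this bordism is obtained from $M$ by attaching $\nu L_l$ along $Y_l$ for each $l\ne i$. By (3), $\lambda_if$ is null-homotopic on these $Y_l$. So it extends over the bordism.

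We obtain a class in $H^1(M_i;C_i)$. The manifold $M_i$ is the double of $X_i$. On each half, the class is the canonical one given by $H_1(X_i)=C_i$, because $H_1(X)$ and $H_1(X')$ surject onto the first homology of the respective halves. Since $Y_i$ is connected, Mayer–Vietoris shows that these two restrictions determine the class. It therefore extends over $W_i$, as required.

**Step 3: an ambient manifold.** Choose a framed null-bordism $W\to BG$ of $(M,f)$. By (S1), we may assume that $W$ is connected and that
$$\pi_1W=G\ \text{ compatibly with }f,\qquad \pi_jW=0\quad(1<j<q).\tag{4}$$
Put $Z=P\cup_MW$. This is a framed manifold with boundary $S^{n+2}$. In $Z^\circ=Z\setminus\operatorname{int}D_0$, the cores of the tubes form an embedded copy of $L\times I$ joining $L$ to $L'$.

*Claim.* Condition (4) implies that $Z$ is $(q-1)$-connected and that $\pi_qW\to\pi_qZ$ is onto.

Up to homotopy, $Z^\circ$ is $W$ with $\nu L$ attached along $\partial\nu L$. Hence
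$$\pi_1Z=G/\langle\!\langle g_1,\dots,g_m\rangle\!\rangle=1,\qquad H_j(Z^\circ,W)\cong H_j(\nu L,\partial\nu L).$$
For $j=2$, the relative group is $\bigoplus C_i$, and its boundary map to $H_1(W)=H_1(G)$ is an isomorphism. For $3\le j\le q$, the relative group vanishes: this range is empty for surfaces, and for spheres the group is $H_{j-2}(L)=0$. So $H_j(W)\to H_j(Z)$ is onto for $2\le j\le q$.

In both cases, Lemma 4.1 gives $H_j(G)=H_j(\Phi)=0$ for $2\le j\le q$. By (4), $H_j(W)=0$ for $2\le j<q$, so $Z$ is $(q-1)$-connected. The Hopf exact sequence
$$\pi_qW\to H_q(W)\to H_q(G)=0$$
then shows that $\pi_qW$ surjects onto $H_q(Z)=\pi_qZ$. This proves the claim.

**Step 4: surgery away from the tubes.** By (S2), a sequence of surgeries on $q$-spheres makes $Z$ contractible.

By the claim and general position, the first surgery sphere is homotopic to an embedded sphere in the interior of $W$. By (S3) and isotopy extension, we may perform that surgery inside $W$.

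Surgery on a $q$-sphere in a $(2q+1)$-manifold does not change the homotopy groups below degree $q$. So (4) persists, and the claim applies again. Inductively, all the surgeries can be performed inside $W$. We may therefore assume that $Z$ is contractible.

Now $\Sigma=Z\cup D^{n+3}$ is a homotopy sphere of dimension at least 5. By [KM, §2] and the h-cobordism theorem, $\Sigma\mathbin\#(-\Sigma)$ is the standard sphere. Taking this connected sum inside $W$, we may assume that $\Sigma$ itself is standard.

Then $Z^\circ$ is the complement of two disjoint smooth balls in $S^{n+3}$. The disc theorem gives $Z^\circ\cong S^{n+2}\times I$, respecting the identifications of both ends. The cores of the tubes form the required concordance. ∎

**Proof of Theorem A.** Alexander duality gives $H_1(X)=\mathbb Z^m$ and $H_2(X)=0$. Hence $H_2(\pi)=0$. By Stallings' theorem, the meridian map $\Phi\to\pi$ is an isomorphism on pro-2 completions, so $(\ast)$ holds.

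By Proposition 5.1, $L$ is concordant to a split union of even-dimensional knots. Each of these is slice [Ke], and their slice discs can be placed in disjoint half-balls. ∎

**Proof of Theorem C.** Condition $(\ast)$ is sufficient by Proposition 5.1.

Conversely, suppose $L$ is concordant to a split link with group $\pi'$. Both link exteriors include into the concordance exterior by homology equivalences, and corresponding meridians become conjugate there. Stallings' theorem identifies the lower central quotients, and the pro-2 completions, of $\pi$ and $\pi'$.

The natural map $\pi'\to\Phi$ is also an isomorphism on lower central quotients, because a nilpotent group with cyclic abelianization is cyclic. This gives $(\ast)$, together with isomorphisms $\pi/\gamma_j\pi\cong\Phi/\gamma_j\Phi$.

Blanlœil and Saeki [BS] proved that two closed connected surfaces in $S^4$ are concordant exactly when they are diffeomorphic and have equal normal Euler numbers. Each such concordance misses an arc joining the two boundary spheres, so it can be placed in $D^4\times I$. Thus the split case can be treated one component at a time. This gives the second assertion.

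If $L$ is orientable, then $\Phi$ is free and all Euler numbers vanish. If its lower central quotients are free nilpotent on the meridians, then $(\ast)$ holds, and $L$ is concordant to a trivial link. Conversely, for a link concordant to a trivial one, the meridians give surjections
$$\Phi/\gamma_j\Phi\to\pi/\gamma_j\pi\cong\Phi/\gamma_j\Phi.$$
These are isomorphisms, since finitely generated nilpotent groups are Hopfian. ∎

## 6. Proof of Corollary D

Call a homomorphism of finitely presented groups *admissible* if it is bijective on $H_1$, surjective on $H_2$, and has normally generating image. We use two properties of Levine's algebraic closure $F^{alg}$ [Le]:

- It is the direct limit of a sequence of admissible maps $F=P_0\to P_1\to\cdots$.
- If $P\to P'$ is admissible, every homomorphism $P\to F^{alg}$ extends over $P'$.

By Stallings' theorem, each $P_i'=P_i/\gamma_\omega P_i$ is parafree, and these groups embed compatibly in $F^{nil}=\varprojlim F/\gamma_jF$. By Theorem B, $P_i\to P_i'$ is admissible. Hence $\gamma_\omega P_i$ dies in $F^{alg}$, and
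$$F^{alg}=\varinjlim P_i'\subset F^{nil}.$$
So $F^{alg}$ is residually nilpotent. Theorem B also shows that each $F\to P'_i$ is a homology isomorphism, and therefore so is $F\to F^{alg}$.

The mapping cone of $BF\to BF^{alg}$ is thus simply connected and acyclic, hence contractible. Levine's invariant lies in its third homotopy group, so it vanishes.

Now let $\pi$ be the group of a link in $S^3$ with vanishing Milnor invariants. The meridian map $F\to\pi$ is an isomorphism on all lower central quotients, and the longitudes lie in $\gamma_\omega\pi$ [Mi]. Hence $G=\pi/\gamma_\omega\pi$ is parafree, and $F\to G$ is a homology isomorphism by Theorem B. The exact sequence
$$0=H_2(G)\to\gamma_\omega\pi/[\pi,\gamma_\omega\pi]\to H_1(\pi)\xrightarrow{\ \cong\ }H_1(G)$$
gives $[\pi,\gamma_\omega\pi]=\gamma_\omega\pi$.

Orr's invariant [Or] is the class of a map from $S^3$ to the mapping cone of $BF\to BF^{nil}$. This map is given on the link exterior by $\pi\to F^{nil}$, and is extended by coning off the meridians. Since the longitudes already die in $G$, it factors through the mapping cone of $BF\to BG$. That cone is also simply connected and acyclic, so the invariant vanishes. ∎
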